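\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conclusion}[theorem]{Conclusion}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\covol}{covol}

\title[Universal forms over quartic fields]{Only finitely many quartic fields have a universal quadratic form of rank at most eleven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that only finitely many totally real quartic fields admit a universal quadratic lattice, classical or not, of rank at most $11$. The same holds for quartic orders, and for them the bound is optimal. For biquadratic fields it is optimal provided that an explicit recurrence sequence has infinitely many square-free terms. For an arbitrary rank $r$, we show that only $O_r((\log X)^{24r})$ totally real quartic fields of discriminant at most $X$ admit a universal lattice of rank $r$.

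The main tool is the study of limits of rescaled orders in the space of lattices.
\end{abstract}

\maketitle

\section{Introduction}

By Lagrange's theorem, four squares suffice to represent every positive integer. Maass \cite{Ma} found that three squares do the same for the totally positive integers of $\Q(\sqrt5)$. A totally positive definite quadratic form, or more generally a quadratic lattice, is called universal if it represents all totally positive integers. Such lattices exist over every totally real field $K$ \cite{HKK}. We write $m(K)$ for their least rank, and define $m(\OO)$ in the same way for an order $\OO$. Blomer and Kala \cite{BK} discovered that universal forms may need arbitrarily many variables.

Much work has concerned rank three. Chan, Kim and Raghavan \cite{CKR} determined the quadratic fields with a universal classical ternary form, and Kr\'asensk\'y, Tinkov\'a and Zemkov\'a \cite{KTZ} proved that no biquadratic field has one. Kramer and Kr\'asensk\'y \cite{KK} extended this to all quartic fields, and Kala, Kominers, Oller and Yatsyna \cite{KKOY} to all degrees above two, which settles Kitaoka's conjecture. Kala and Yatsyna \cite{KY} had earlier obtained finiteness in rank three for each fixed degree.

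For higher ranks, the threshold is known in degree two. Kim, Kim and Park \cite{KKP} showed that only finitely many real quadratic fields satisfy $m(K)\le7$, whereas Kim \cite{Ki} found infinitely many with $m(K)\le8$. The paper \cite{KTZ} ends by asking for which $n$ there are infinitely many biquadratic fields with a universal $n$-ary form. Man \cite{Man} proved that these fields have density zero for every $n$. Kala and Man \cite{KM} showed that $m(K)$ grows like a power of the discriminant for biquadratic fields of unit signature rank at least $3$, and gave a family in which it grows at most logarithmically. To our knowledge, finiteness has not been established for any $n\ge4$. We prove it for all $n\le11$, for all quartic fields, and without assuming that the lattice is classical or free.

\begin{theorem}\label{Thm:Main}
Only finitely many totally real quartic fields admit a universal quadratic lattice of rank at most $11$. More generally, only finitely many totally real quartic orders $\OO$ satisfy $m(\OO)\le11$.
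\end{theorem}

Exceptions have to be allowed: Kr\'asensk\'y and Scharlau have announced a universal nonclassical ternary form over $\Q(\sqrt2,\sqrt5)$, see \cite[Section~1]{KKOY}. Our proof is ineffective and does not list the exceptions.

The second theorem concerns every rank. In particular, it rules out polynomial families like Kim's in degree four.

\begin{theorem}\label{Thm:General}
Let $r$ be a positive integer.
\begin{enumerate}
\item With finitely many exceptions, every totally real quartic field with $m(K)\le r$ has a quadratic subfield whose discriminant is bounded in terms of $r$.
\item The number of totally real quartic orders with $m(\OO)\le r$ and discriminant at most $X$ is $O_r\bigl((\log X)^{24r}\bigr)$.
\end{enumerate}
\end{theorem}

The third theorem explains the threshold $12=4\cdot3$ and shows that it is attained.

\begin{theorem}\label{Thm:Sharp}
Let $F$ be a real quadratic field, and let $\OO$ run through the totally real quartic orders containing $\OO_F$.
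\begin{enumerate}
\item With finitely many exceptions, $m(\OO)\ge m(F)+9$.
\item If $F$ has narrow class number one, then $m(\OO)\ge4m(F)$ with finitely many exceptions, and equality holds for infinitely many orders in biquadratic fields.
\item Put $\varphi=\frac{1+\sqrt5}2$ and $D_k=(\varphi^{12k}+\varphi^{-12k}-1)^2-4$ for $k\ge1$. If $D_k$ is square-free, then $\Q(\sqrt5,\sqrt{D_k})$ admits a universal diagonal form in $12$ variables.
\end{enumerate}
\end{theorem}

Since $m(\Q(\sqrt5))=3$, the bound in Theorem~\ref{Thm:Main} is optimal for orders. If infinitely many $D_k$ are square-free, as $D_1=11\cdot17\cdot19\cdot29$ is, then the answer to the question of \cite{KTZ} is exactly $n\ge12$. We do not prove this square-freeness. The family in \cite{KM} depends on a hypothesis of the same type.

Section~\ref{Sec:Prelim} fixes the notation, and Section~\ref{Sec:Idea} outlines the argument and divides it into two cases. Section~\ref{Sec:Prep} collects lemmas on lattices in $\R^4$. Section~\ref{Sec:Cases} treats both cases and proves all the lower bounds. Section~\ref{Sec:Higher} contains the counting argument and the construction.

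\section{Preliminaries}\label{Sec:Prelim}

\subsection{Orders and lattices}
Products, quotients, square roots and absolute values of vectors in $\R^d$ are taken coordinatewise. We write $\alpha\prec\beta$ (resp.\ $\alpha\preccurlyeq\beta$) if $\alpha_i<\beta_i$ (resp.\ $\alpha_i\le\beta_i$) for all $i$, and we also use $\ll$ coordinatewise. The maximum norm is denoted by $\|\cdot\|$. For a lattice $\Lambda$, let $\lambda_1\le\lambda_2\le\cdots$ be its successive minima in this norm, and put $\Lambda^+=\{\alpha\in\Lambda:\alpha\succ0\}$.

By Mahler's criterion, the lattices of covolume $1$ with $\lambda_1\ge c>0$ form a compact set. Hence each of them has a basis of norm $O_c(1)$, and contains $d$ linearly independent vectors $\alpha\succ0$ of norm $O_c(1)$.

Throughout, $\OO$ is an order of discriminant $\Delta$ in a totally real quartic field $K$. Orders are counted up to isomorphism, so only finitely many have bounded discriminant. After ordering the embeddings of $K$, we identify $\alpha\in K$ with $(\alpha_1,\dots,\alpha_4)\in\R^4$. Then $\OO$ is a lattice of covolume $\sqrt\Delta$, and the norm is $\mathcal N(\alpha)=\alpha_1\alpha_2\alpha_3\alpha_4$.

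\subsection{Quadratic forms}
A \emph{quadratic $\OO$-lattice} is a finitely generated $\OO$-module $L$ which spans a totally positive definite quadratic space $(V,Q)$ over $K$ and satisfies $Q(L)\subseteq\OO$. Its \emph{rank} is $\dim_KV$, and it is \emph{universal} if $\OO^+\subseteq Q(L)$. The same definitions apply to quadratic orders. The polar form $B$, with $B(x,x)=Q(x)$, satisfies
\begin{equation}\label{Eq:CS}
2B(x,y)\in\OO,\qquad |B(x,y)|\preccurlyeq\sqrt{Q(x)Q(y)}\qquad(x,y\in L).
\end{equation}
We fix $r$ and put $w=4r$ and $C=6^w$. Whenever $m(\OO)\le r$, the letter $L$ denotes a universal $\OO$-lattice of rank at most $r$.

\subsection{Two external results}
We need Schmidt's subspace theorem and a special case of the description of closed torus orbits by Tomanov and Weiss.

\begin{theorem}[{\cite[Chapter~VI]{Sc}}]\label{Thm:Schmidt}
Let $l_1,\dots,l_s$ be linearly independent linear forms in $s\ge2$ variables with real algebraic coefficients, and let $\kappa>0$. The nonzero $x\in\Z^s$ with $|l_1(x)\cdots l_s(x)|<\|x\|^{-\kappa}$ lie in finitely many proper subspaces of $\Q^s$.
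\end{theorem}

\begin{theorem}[\cite{TW}]\label{Thm:TW}
Let $D$ be the diagonal torus of $\mathrm{SL}_d$ and let $g\in\mathrm{SL}_d(\R)$. If the orbit of $g\Z^d$ under the identity component of $D(\R)$ is closed in the space of lattices of covolume $1$, then $g^{-1}Dg$ is defined over $\Q$.
\end{theorem}

\section{Idea of the proof}\label{Sec:Idea}

Consider a sequence of distinct orders with $m(\OO)\le r$, so that $\Delta\to\infty$. Put
\[
\tau(\OO)=\min\{\|\alpha\|:\alpha\in\OO\setminus\Z\}.
\]
Only finitely many algebraic integers of degree at most $4$ have all conjugates below a given bound. Each of degree $4$ lies in only finitely many quartic orders, and each of degree $2$ in only finitely many quadratic orders. After passing to a subsequence, we are therefore in one of two cases:
\begin{enumerate}
\item[(I)] $\tau(\OO)\to\infty$;
\item[(II)] all the fields contain a fixed real quadratic field $F$, and $\OO\cap F$ is a fixed order $R$.
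\end{enumerate}

In both cases we study limits of the lattices $b^{-1}\OO$ with $b\succ0$. Although the ring structure is lost in the limit, the positive vectors remain values of a semidefinite quadratic map in $w$ integer variables. This forces the limit to be algebraic, up to scaling the coordinates.

In Case (I), some limit contains a vector on a coordinate axis, and we show that this is impossible for any $r$. In Case (II), we attach a square in the plane to each element of small norm. The squares essentially do not overlap, and the subspace theorem shows that they fit together at their vertices. From four suitably placed squares we obtain four mutually orthogonal subspaces of $V$, each of dimension at least $3$.

The use of \eqref{Eq:CS} to force orthogonality is familiar from \cite{BK} and from the escalations in \cite{KTZ}. Bounding ranks by counting short vectors, as in Lemma~\ref{Lemma:Empty}, goes back to \cite{Ya,KT}.

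\section{Preparation for the proof}\label{Sec:Prep}

\subsection{Limits of universal lattices}
Call a lattice $\Lambda\subset\R^4$ \emph{covered} if there are a free $\Z$-module $M$ of rank at most $w$ and positive semidefinite quadratic forms $q_1,\dots,q_4$ on $M\otimes\R$ such that $q=(q_1,\dots,q_4)$ satisfies
\[
\Lambda^+\subseteq q(M)\subseteq\Lambda.
\]
If $m(\OO)\le r$ and $b\succ0$, then $b^{-1}\OO$ is covered: take $M=L$ and $q=Q/b$.

The null space of $q_1+\dots+q_4$ is the radical of the bilinear map $q(x+y)-q(x)-q(y)$. This map is $\Lambda$-valued on $M$, so its radical is a rational subspace. Factoring it out, we may always assume that $q_1+\dots+q_4$ is positive definite.

\begin{lemma}\label{Lemma:Limit}
If a lattice is a limit of covered lattices, then it is covered.
\end{lemma}

\begin{proof}
Let $g_n\to g$ in $\mathrm{GL}_4(\R)$, and let $g_n\Z^4$ be covered by $(M_n,q^{(n)})$. List all $z\in\Z^4$ with $gz\succ0$ as $z_1,z_2,\dots$. For each $j$ and all large $n$, choose $x_{n,j}\in M_n$ with $q^{(n)}(x_{n,j})=g_nz_j$. For fixed $j<k$, the integer vectors
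\[
g_n^{-1}\bigl(q^{(n)}(x_{n,j}+x_{n,k})-q^{(n)}(x_{n,j})-q^{(n)}(x_{n,k})\bigr)
\]
are bounded by the Cauchy--Schwarz inequality. Along a diagonal subsequence, each of them is eventually equal to a constant $z_{jk}$. On $\bigoplus_j\Z e_j$ define
\[
q\Bigl(\sum_j c_je_j\Bigr)=g\Bigl(\sum_j c_j^2z_j+\sum_{j<k}c_jc_kz_{jk}\Bigr)=\lim_{n\to\infty} q^{(n)}\Bigl(\sum_j c_jx_{n,j}\Bigr).
\]
The values of $q$ lie in $g\Z^4$ and include all its positive vectors. Each $q_i$ is positive semidefinite, and $q_1+\dots+q_4$ has rank at most $w$. The quotient $M$ by the radical thus embeds in a Euclidean space of dimension at most $w$, with squared length $q_1+\dots+q_4$. It is discrete there, because $g\Z^4$ is discrete. Hence $M$ is free of rank at most $w$.
\end{proof}

\begin{lemma}\label{Lemma:Algebraic}
If $g\Z^4$ is covered, then every row of $g$ is a positive multiple of a vector with algebraic entries.
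\end{lemma}

\begin{proof}
The components of $g^{-1}q$ are quadratic forms with integer coefficients. Let $P$ be the set of rows $y\in\R^4$ for which the form $yg^{-1}q$ is positive semidefinite. The directions of the positive lattice vectors are dense in the positive orthant, so $y\in P$ if and only if $yg^{-1}\succcurlyeq0$. Thus the rows of $g$ span the four extreme rays of $P$. The set of points of norm $1$ on these rays is finite, and it is defined by a first-order formula with integer coefficients in the language of ordered fields. By the Tarski--Seidenberg theorem, its points have algebraic coordinates.
\end{proof}

\subsection{Empty boxes}
We say that $b\succ0$ is \emph{empty} for $\Lambda$ if no $\alpha\in\Lambda^+$ satisfies $\alpha\prec b$.

\begin{lemma}\label{Lemma:Empty}
Let $m(\OO)\le r$.
\begin{enumerate}
\item For every nonzero $\beta\in\OO$ there is $\alpha\in\OO^+$ with $\alpha\prec C|\beta|$.
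\item If $a\succ0$ and $b$ is empty for $\Lambda=a\OO$, then $b_1b_2b_3b_4\le C^4\covol\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $b=C|\beta|$ is empty for $\OO$. For $i=1,\dots,4$ in turn, replace $b_i$ by
\[
\min\{\alpha_i:\alpha\in\OO^+,\ \alpha_j<b_j\text{ for all }j\ne i\}.
\]
Such $\alpha$ exist, since Minkowski's theorem provides a nonzero square with three arbitrarily small coordinates. The resulting $b$ is still empty and satisfies $b\succcurlyeq C|\beta|$. The sum $\gamma$ of the four minimizing elements satisfies $b\preccurlyeq\gamma\preccurlyeq4b$. Hence $0\prec\gamma+k\beta\preccurlyeq5b$ for the $2C-1$ integers $k$ with $|k|<C$, and $L$ represents all these elements.

Equip $L\otimes_\Z\R$ with the norm $\max_i(Q(x)_i/b_i)^{1/2}$. Since $b$ is empty, nonzero vectors of $L$ have norm at least $1$. Packing balls of radius $\frac12$ shows that at most $(2\sqrt5+1)^w<C$ vectors of $L$ have norm at most $\sqrt5$, a contradiction.

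(2) We may assume that $\Lambda=\OO$. If the inequality fails, Minkowski's theorem gives a nonzero $\beta\in\OO$ with $C|\beta|\preccurlyeq b$, which contradicts (1).
\end{proof}

\subsection{Rescaling a lattice}
The next lemma is a variant of the fact that one compact set meets all diagonal orbits, see \cite{TW}.

\begin{lemma}\label{Lemma:Rescale}
Let $\Lambda\subset\R^d$ be a lattice with $\lambda_1\ge1$. There is $b\succcurlyeq(1,\dots,1)$ such that $b^{-1}\Lambda$ satisfies $1/(d-1)!\le\lambda_1\le\lambda_d\le1$.
\end{lemma}

\begin{proof}
We arrange $1/(k-1)!\le\lambda_1\le\lambda_k\le1$ by induction on $k$. For $k=1$, divide by a scalar. In the step from $k$ to $k+1$, we may assume that $\lambda_{k+1}>1$. Then the lattice vectors of norm at most $1$ span a real subspace $W$ of dimension $k$. Let $I$ be the set of coordinates that gives a largest $k\times k$ minor, in absolute value, of a basis of $W$. By Cramer's rule, $\|x\|\le k\max_{i\in I}|x_i|$ on $W$.

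Divide the coordinates outside $I$ by $t\ge1$. The nonzero lattice vectors coming from $W$ keep norm at least $1/k!$, while the covolume tends to $0$ as $t\to\infty$. So there is a least $t$ at which a lattice vector coming from outside $W$ has norm $1$. For this $t$ we have $1/k!\le\lambda_1\le\lambda_{k+1}\le1$.
\end{proof}

\section{Proof in the two cases}\label{Sec:Cases}

\subsection{Case (I)}
Consider all lattices $b^{-1}\OO$ of covolume $1$, where $b\succ0$, $m(\OO)\le r$, and the embeddings are ordered arbitrarily. Let $\X$ be the closure of this set in the space of lattices of covolume $1$. It is invariant under permutations of coordinates and under the group $A$ of positive diagonal matrices of determinant $1$. By Lemmas~\ref{Lemma:Limit} and~\ref{Lemma:Algebraic}, it is a \emph{countable} union of $A$-orbits.

\begin{proposition}\label{Prop:Hyperplane}
No lattice in $\X$ has three linearly independent vectors in a coordinate hyperplane.
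\end{proposition}

\begin{proof}
Suppose otherwise, and put $\kappa=1/(256C^4)$. The dual of the given lattice has a primitive vector $\delta$ on a coordinate axis. After applying an element of $A$, we have $\|\delta\|<1$, and $\delta$ is orthogonal to three independent lattice vectors of norm less than $\kappa$. The existence of such a primitive dual vector is an open condition, so it also holds for some $b^{-1}\OO$. For this lattice, $\delta/b$ is a nonzero element of $K$, so no coordinate of $\delta$ vanishes.

Pass to $\Lambda=|\delta|b^{-1}\OO$. This only shortens lattice vectors, and it turns $\delta$ into a primitive dual vector with entries $\pm1$. Permuting coordinates and changing the sign of $\delta$, we may assume that $\delta_3=\delta_4=-1$. Let $\mu_1\le\mu_2\le\mu_3<\kappa$ be the successive minima of $U=\Lambda\cap\delta^\perp$. Euclidean lengths are at most twice the maximum norm, so
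\[
\covol\Lambda=\tfrac12\covol U\le4\mu_1\mu_2\mu_3.
\]
Choose $v\in U$ with $\|v\|=\mu_1$. Interchanging the first two coordinates if necessary, we may assume that $|v_1|\ge|v_2|$.

We claim that $(\mu_1/2,\mu_2/2,1/4,1/4)$ is empty for $\Lambda$. If $\alpha\in\Lambda^+$ lies below it, then $|\delta\cdot\alpha|<1$, so $\alpha\in U$. Every positive vector $x\in U$ satisfies $x_3+x_4\le x_1+x_2$, and hence $\|x\|\le x_1+x_2$. Thus $\|\alpha\|<\mu_2$, and $\alpha$ is an integer multiple of $v$. We may then take $v\succ0$, and we get $\mu_1\le2v_1\le2\alpha_1<\mu_1$. This proves the claim.

Lemma~\ref{Lemma:Empty}(2) now gives $\mu_1\mu_2/64\le4C^4\mu_1\mu_2\mu_3$. Hence $\mu_3\ge\kappa$, a contradiction.
\end{proof}

\begin{proposition}\label{Prop:Axis}
No lattice in $\X$ has a nonzero vector on a coordinate axis.
\end{proposition}

\begin{proof}
Otherwise the closed set $\Y$ of lattices in $\X$ which contain $(1,0,0,0)$ as a primitive vector is nonempty. It is a countable union of orbits of $A_1=\{a\in A:a_1=1\}$. Deleting the first coordinate gives a continuous $A_1$-equivariant map $\pi$ from $\Y$ to the space of lattices of covolume $1$ in $\R^3$. It is proper by Mahler's criterion, since $\lambda_1(\Lambda)\ge\min\{1,\lambda_1(\pi\Lambda)\}$.

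By Lemma~\ref{Lemma:Rescale} with $d=3$, one compact subset of $\Y$ meets every $A_1$-orbit. Zorn's lemma therefore gives a minimal nonempty closed invariant set $\Y_0\subseteq\Y$. Orbits are $\sigma$-compact, so by Baire's theorem one of the countably many orbits in $\Y_0$ has an interior point in $\Y_0$. This orbit is open in $\Y_0$, and by minimality it equals $\Y_0$. Write $\Y_0=A_1\Lambda$ and $\Gamma=\pi\Lambda$. As $\pi$ is proper, the orbit of $\Gamma$ is closed.

By Theorem~\ref{Thm:TW}, the diagonal matrices which map $\Q\Gamma$ into itself form a $\Q$-algebra $E$ with $E\otimes\R=\R^3$. If $E$ is not a field, it has a factor $\Q$, whose idempotent is the projection to a coordinate axis. The complementary coordinate plane is then spanned by vectors of $\Gamma$. Its preimage in $\Lambda$ contradicts Proposition~\ref{Prop:Hyperplane}.

So $E$ is a totally real cubic field, and Dirichlet's unit theorem gives $a\in A_1\setminus\{1\}$ with $a\Gamma=\Gamma$. The compact set $\Y_0\cap\pi^{-1}(\Gamma)$ is a single orbit of the countable stabilizer of $\Gamma$. By Baire's theorem it has an isolated point, so it is discrete and hence finite. Thus $a^k\Lambda=\Lambda$ for some $k\ge1$. The last three entries of $a^k$ are the conjugates of an element of $E\setminus\{1\}$, so none of them is $1$. Therefore $(a^k-1)\Lambda$ is a subgroup of $\Lambda$ of rank $3$ in the hyperplane $x_1=0$. This again contradicts Proposition~\ref{Prop:Hyperplane}.
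\end{proof}

Now suppose that $\tau=\tau(\OO)\to\infty$. The lattice $(1,\tau,\tau,\tau)^{-1}\OO$ has $\lambda_1\ge1$. Lemma~\ref{Lemma:Rescale} gives $b\succcurlyeq(1,\tau,\tau,\tau)$ such that all successive minima of $b^{-1}\OO$ lie in $[\frac16,1]$. This lattice contains the vector $b^{-1}$, so $1\le b_1\le6$ once $\tau>6$. Normalize the covolume, which changes the scale by a bounded factor, and pass to a convergent subsequence. The limit lies in $\X$ and has a nonzero vector on the first axis, contrary to Proposition~\ref{Prop:Axis}.

\begin{conclusion}\label{Concl:I}
If $m(\OO)\le r$, then $\tau(\OO)$ is bounded in terms of $r$. Hence, with finitely many exceptions, $K$ has a quadratic subfield $F$ such that $\OO\cap F$ belongs to a finite set of orders depending only on $r$. This proves Theorem~\ref{Thm:General}(1).
\end{conclusion}

\subsection{Case (II): squares attached to elements}\label{Subsec:Squares}
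Fix $F\subset\R$, with conjugation $\xi\mapsto\xi'$, and an order $R$ of $F$. Let $\OO\cap F=R$, and order the embeddings so that $\xi\in F$ corresponds to $(\xi,\xi,\xi',\xi')$. Put $\ell=\log\sqrt\Delta$. For $\beta\in K^\times$ and $p\in\R^2$, define
\[
h_\beta(p)=\max\bigl\{\log|\beta_1\beta_3|-p_1,\ \log|\beta_2\beta_4|-\ell+p_1,\ \log|\beta_1\beta_4|-p_2,\ \log|\beta_2\beta_3|-\ell+p_2\bigr\}.
\]
Note that $h_{\xi\beta}=h_\beta+\log|\xi\xi'|$ for $\xi\in F^\times$. If $|\mathcal N(\beta)|<\sqrt\Delta$, then the set where $h_\beta\le0$ is the square
\[
S(\beta)=\bigl[\log|\beta_1\beta_3|,\ \ell-\log|\beta_2\beta_4|\bigr]\times\bigl[\log|\beta_1\beta_4|,\ \ell-\log|\beta_2\beta_3|\bigr]
\]
of side $\ell-\log|\mathcal N(\beta)|$, and $|h_\beta(p)|$ is the distance from $p$ to its boundary in the maximum norm. Every $p$ has the form $p(b)=(\log b_1b_3,\log b_1b_4)$ for some $b\succ0$ with $b_1b_2b_3b_4=\sqrt\Delta$. For such $b$,
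\begin{equation}\label{Eq:Height}
\exp h_\beta(p(b))=\max_{i=1,2}\frac{|\beta_i|}{b_i}\cdot\max_{j=3,4}\frac{|\beta_j|}{b_j}\le\|\beta/b\|^2.
\end{equation}
The eight relabelings of the embeddings which preserve the partition $\{1,2\},\{3,4\}$ act on this picture as the symmetries of a square, up to translation.

We call $v\in\OO^+$ \emph{reduced} if it has the least norm in $Fv\cap\OO^+$. For example, $1$ is reduced.

\begin{lemma}\label{Lemma:Packing}
There is a constant $c=c(R)$ with the following properties.
\begin{enumerate}
\item If $\beta,\gamma\in\OO$ are linearly independent over $F$, then $h_\beta+h_\gamma\ge-c$.
\item If $v$ is reduced and $0\ne\beta\in Fv\cap\OO$, then $h_\beta\ge h_v-c$.
\item If $v$ is reduced, then $h_\beta\ge-|h_v|-c$ for every nonzero $\beta\in\OO$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sublattice $R\beta+R\gamma$ of $\OO$ has covolume
\[
\disc R\cdot|\beta_1\gamma_2-\beta_2\gamma_1|\cdot|\beta_3\gamma_4-\beta_4\gamma_3|.
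\]
This is at least $\sqrt\Delta$, and by \eqref{Eq:Height} it is at most $4\disc R\cdot\sqrt\Delta\,\exp(h_\beta+h_\gamma)$. This gives (1). For (2), write $\beta=\xi v$, and choose $\zeta$ from a fixed finite subset of $R$ so that $\zeta\xi\succ0$. Since $v$ is reduced, $\zeta\zeta'\xi\xi'\ge1$. Part (3) follows from (1) and (2).
\end{proof}

For the rest of this section, we consider a sequence of orders as in Case (II). We suppress its index and pass to subsequences freely. A \emph{cusp} is a sequence of reduced elements $v$ such that the side of $S(v)$ tends to infinity. In particular, $1$ is a cusp. A sequence of points $p$ is a \emph{boundary point} if $h_v(p)=O(1)$ for some cusp $v$. It lies \emph{deep} in a sequence of squares if it lies inside them and its distance from their boundaries tends to infinity. By Lemma~\ref{Lemma:Packing}(3),
\begin{equation}\label{Eq:NotDeep}
\text{a boundary point never lies deep in $S(\beta)$ with $0\ne\beta\in\OO$.}
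\end{equation}

The key step is that the square of a cusp has neighbours on both sides of each vertex.

\begin{proposition}\label{Prop:Corner}
Let $v$ be a cusp, $p$ a vertex of $S(v)$, and $e$ a side of $S(v)$ through $p$. Along a subsequence there is a cusp $u$ such that, up to bounded errors, the following holds. The squares $S(u)$ and $S(v)$ lie on opposite sides of the line through $e$, and one side of $S(u)$ contains a segment of $e$ which starts at $p$ and whose length tends to infinity.
\end{proposition}

\begin{proof}
By symmetry, let $p$ be the upper left vertex and $e$ the left side. Then $p=p(b)$ for
\[
b=\bigl(v_1,\,v_2,\,v_3,\,\sqrt\Delta/(v_1v_2v_3)\bigr).
\]
For a fixed $t\ge1$, put $a_t=(t,t^{-1},t^{-1},t)$. The point $p(b/a_t)=p-(0,2\log t)$ eventually lies on $e$. By Lemma~\ref{Lemma:Packing}(3) and \eqref{Eq:Height}, we then have $\lambda_1(a_tb^{-1}\OO)\ge\exp(-c/2)$. Hence we may assume that $b^{-1}\OO$ converges to a lattice $\Lambda$, and all the lattices $a_t\Lambda$ with $t\ge1$ lie in one compact set.

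The lattice $\Lambda$ is an $R$-module and contains $\bar v=\lim v/b=(1,1,1,0)$. Write $\Q\Lambda=F\bar v\oplus Fz$. As $\Lambda$ spans $\R^4$, we have $z_1\ne z_2$ and $z_4\ne0$. By Lemma~\ref{Lemma:Limit}, $\Lambda$ is covered by some $(M,q)$ with $q_1+\dots+q_4$ positive definite. By Lemma~\ref{Lemma:Algebraic}, the number $\theta=z_1=z_1/\bar v_1$ is algebraic. We claim that $\theta\in F$.

For $t=1,2,\dots$, choose $x_t\in M$ with $q(x_t)\succ0$ and $\|a_tq(x_t)\|\ll1$. Then
\begin{equation}\label{Eq:xt}
(q_1+q_4)(x_t)\ll t^{-1},\qquad\|x_t\|^2\ll t.
\end{equation}
Since $0<q_4(x_t)\to0$, we have $\|x_t\|\to\infty$, and no line contains infinitely many $x_t$. Let $U\subseteq M\otimes\Q$ be a subspace of least dimension $s\ge2$ that contains infinitely many $x_t$. On $U$, write $q=G\bar v+Hz$, where $G$ and $H$ are $F$-valued quadratic forms. Using a basis of $U\cap M$, we regard them as symmetric matrices over $F$. Then
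\[
q=(G+\theta H,\ G+z_2H,\ G'+z_3H',\ z_4H')\quad\text{on }U,
\]
and $H\ne0$ because $q_4(x_t)>0$.

Let $k$ be the rank of $q_1+q_4$ on $U$. By semidefiniteness, its null space is the common kernel of $G+\theta H$ and $H'$. This space is cut out by $k$ independent linear forms with real algebraic coefficients, each of which is $O(t^{-1/2})$ at $x_t\in U$. Complete them to $s$ independent forms by coordinate functions. If $2k>s$, then by \eqref{Eq:xt} the product of all these forms at $x_t$ is $\ll t^{(s-2k)/2}\le t^{-1/2}\ll\|x_t\|^{-1}$. By Theorem~\ref{Thm:Schmidt}, this contradicts the minimality of $U$. Hence $2k\le s$.

Let $\sigma$ be an automorphism of $\overline\Q$ which is nontrivial on $F$. The subspaces
\[
\im(G+\theta H)+\im H'\qquad\text{and}\qquad\im(G'+\sigma(\theta)H')+\im H
\]
of $\overline\Q^{\,s}$ are conjugate under $\sigma$, and both have dimension $k$. Their sum contains the images of $G,H,G',H'$. It is the whole space, because the nonsingular matrix of $q_1+\dots+q_4$ is a real linear combination of these four matrices. Since $2k\le s$, the sum is direct. In particular, $\im(G+\theta H)\cap\im H=0$. For $\lambda\ne0$, the kernel of $G+(\theta+\lambda)H$ is therefore the common kernel of the symmetric matrices $G+\theta H$ and $H$, and
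\[
\rk\bigl(G+(\theta+\lambda)H\bigr)=\rk(G+\theta H)+\rk H>\rk(G+\theta H).
\]
Conjugation over $F$ preserves rank, so $\theta$ has no other conjugate over $F$. This proves the claim.

A nonzero integer multiple $\bar u$ of $z-\theta\bar v$ now lies in $\Lambda$, and it satisfies $\bar u_1=0$ and $\bar u_2\bar u_4\ne0$. Choose $\beta\in\OO$ with $\beta/b\to\bar u$. Then
\[
S(\beta)-p=\Bigl[\log\frac{|\beta_1\beta_3|}{b_1b_3},\ -\log\frac{|\beta_2\beta_4|}{b_2b_4}\Bigr]\times\Bigl[\log\frac{|\beta_1\beta_4|}{b_1b_4},\ -\log\frac{|\beta_2\beta_3|}{b_2b_3}\Bigr].
\]
Both lower endpoints tend to $-\infty$, the first upper endpoint is bounded, and the second is bounded from below. So $S(\beta)$ is in the required position, and $h_\beta(p)=O(1)$.

It remains to replace $\beta$ by a reduced element. Lemma~\ref{Lemma:Empty}(1) gives $\alpha\in\OO^+$ with $h_\alpha\le h_\beta+2\log C$. Lemma~\ref{Lemma:Packing}(1), applied at the centre of $S(\beta)$, shows that eventually $\alpha\in F\beta$. Let $u\in F\alpha$ be reduced. The function $h_u-h_\beta$ is constant on the plane and at most $2\log C$. It is bounded from below by Lemma~\ref{Lemma:Packing}(3), applied at $p$. Thus $S(u)$ and $S(\beta)$ agree up to a bounded error.
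\end{proof}

\begin{lemma}\label{Lemma:Four}
Along a subsequence there are four cusps, one of them equal to $1$, whose squares $S_1,\dots,S_4$ have the following property: for all $i\ne j$, some boundary point lies deep in the Minkowski average $\frac12(S_i+S_j)$.
\end{lemma}

\begin{proof}
We ignore bounded errors, which do not affect the assertion. Move the origin to the upper right vertex of $S(1)$. Proposition~\ref{Prop:Corner} gives cusps with squares $[0,f]\times[y_-,y_+]$ and $[x_-,x_+]\times[0,g]$, where $x_-,y_-\to-\infty$ and $x_+,y_+\ge0$. If both $x_+$ and $y_+$ tended to infinity, the boundary point $(0,\frac12\min\{y_+,g\})$ would lie deep in the second square, contrary to \eqref{Eq:NotDeep}. So one of them is bounded along a subsequence.

Thus $S(1)$ and the square of another cusp lie side by side and share a vertex. After applying a symmetry, these two squares are, in some order,
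\[
S_1=[-s,0]\times[-s,0],\qquad S_2=[0,t]\times[-t,0],\qquad t\ge s\to\infty.
\]
Apply Proposition~\ref{Prop:Corner} to the upper side of $S_2$ at $(0,0)$ and to the lower side of $S_1$ at $(0,-s)$. We obtain
\[
S_3=[x_1,x_2]\times[0,y],\qquad S_4=[x_3,x_4]\times[-s-z,-s],
\]
where $x_1\le0\le x_4$ and $x_2,-x_3,y,z\to\infty$. In each row of the following table, the point $p$ lies on the boundary of $S_1$ or $S_2$, and $2p$ lies deep in $S_i+S_j$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l|l}
i,j&S_i+S_j&2p\\\hline
1,2&[-s,t]\times[-s-t,0]&(0,-s)\\
1,3&[x_1-s,x_2]\times[-s,y]&(0,0)\\
1,4&[x_3-s,x_4]\times[-2s-z,-s]&(-s,-2s)\\
2,3&[x_1,x_2+t]\times[-t,y]&(t,0)\\
2,4&[x_3,x_4+t]\times[-s-t-z,-s]&(0,-2s)\\
3,4&[x_1+x_3,x_2+x_4]\times[-s-z,y-s]&(0,-s)
\end{array}
\]
This proves the lemma.
\end{proof}

\subsection{Case (II): four orthogonal subspaces}
Each cusp gives rise to a quadratic lattice over $R$.

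\begin{lemma}\label{Lemma:CuspLattice}
Let $v$ be a cusp. Along a subsequence, $\mathfrak a=\{\xi\in F:\xi v\in\OO\}$ is constant, and there is $\rho\ge3$ such that:
\begin{enumerate}
\item some finitely generated $R$-module spans a totally positive definite space of dimension $\rho$ over $F$ and has $\mathfrak a^+$ as its set of nonzero values;
\item $L$ contains $\rho$ vectors $x$ with $Q(x)\ll v$ which are linearly independent over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lattice $\mathfrak a$ contains $R$, and by Lemma~\ref{Lemma:Packing}(2) its nonzero elements satisfy $|\xi\xi'|\ge\exp(-c)$. Minkowski's theorem then bounds $[\mathfrak a:R]$, so we may assume that $\mathfrak a$ is constant.

List $\mathfrak a^+$ as $\xi_1,\xi_2,\dots$ and choose $x_j\in L$ with $Q(x_j)=\xi_jv$. For fixed $j,k$, the element $\beta=2B(x_j,x_k)\in\OO$ satisfies $|\beta|\ll v$. Lemma~\ref{Lemma:Packing}(1), applied at the centre of $S(v)$, shows that eventually $\beta\in Fv$. Then $\beta/v$ is an element of $\mathfrak a$ with bounded conjugates. Along a diagonal subsequence, for every $j,k$ we eventually have $B(x_j,x_k)=g_{jk}v$ with a constant $g_{jk}\in\frac12\mathfrak a$.

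The infinite matrix $(g_{jk})$ is totally positive semidefinite of some rank $\rho\le r$. A nonsingular principal submatrix of size $\rho$ gives (2). Moreover, $(g_{jk})$ is the Gram matrix of vectors spanning a totally positive definite space of dimension $\rho$ over $F$. Their $R$-span is finitely generated, because it pairs into $\frac12\mathfrak a$ with a basis chosen among them. This gives (1).

The space just constructed represents every totally positive element of $F$. This excludes $\rho=1$. It also excludes a binary space $\langle a,ad\rangle$, since at a prime inert in $F(\sqrt{-d})$ the valuations of all its nonzero values have the same parity. Hence $\rho\ge3$.
\end{proof}

Apply Lemma~\ref{Lemma:CuspLattice} to the four cusps of Lemma~\ref{Lemma:Four}, obtaining $\rho_1,\dots,\rho_4$. Let $x$ and $y$ be vectors from part (2) that belong to two different cusps $v$ and $u$. By \eqref{Eq:CS}, the element $\beta=2B(x,y)\in\OO$ satisfies $|\beta|\ll\sqrt{vu}$. If $\beta\ne0$ along a subsequence, then $S(\beta)$ contains $\frac12(S(v)+S(u))$ up to a bounded error, which contradicts \eqref{Eq:NotDeep}. So the four sets of vectors are eventually mutually orthogonal. As $V$ is definite,
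\[
r\ge\rho_1+\rho_2+\rho_3+\rho_4.
\]
For the cusp $1$ we have $\mathfrak a=R$, so the module in part (1) is a universal $R$-lattice. If $R=\OO_F$ and $F$ has narrow class number one, then every $\mathfrak a$ has a totally positive generator, and all four modules become universal after scaling.

\begin{conclusion}\label{Concl:II}
If infinitely many orders satisfy $\OO\cap F=R$ and $m(\OO)\le r$, then $r\ge12$ and $r\ge m(R)+9$. If moreover $R=\OO_F$ and $F$ has narrow class number one, then $r\ge4m(F)$.
\end{conclusion}

Conclusions~\ref{Concl:I} and~\ref{Concl:II} prove Theorem~\ref{Thm:Main} and the lower bounds in Theorem~\ref{Thm:Sharp}.

\section{Ranks twelve and higher}\label{Sec:Higher}

\subsection{Counting the orders}
We now prove Theorem~\ref{Thm:General}(2). By Conclusion~\ref{Concl:I}, we may fix $R=\OO\cap F$ and use the notation of Subsection~\ref{Subsec:Squares}. Implied constants depend only on $R$ and $r$. We embed $R$ in $\R^2$ by $\xi\mapsto(\xi,\xi')$. Since $|\xi\xi'|\ge1$ for $\xi\ne0$, an axis-parallel rectangle of area $O(1)$ contains $O(1)$ points of $R$.

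Fix an integer $N\ge0$, put $T=4^N$, and consider the orders with $m(\OO)\le r$ and $T\le\Delta^{1/4}<4T$. The $R$-module $\OO/R$ is isomorphic to a lattice in $F$. By Minkowski's theorem it has a cyclic submodule of bounded index. So there are $\omega\in\OO$ and a positive integer $n$, the latter depending only on $R$, such that
\begin{equation}\label{Eq:Index}
n\OO\subseteq R+R\omega\subseteq\OO.
\end{equation}
Comparing covolumes and multiplying $\omega$ by a unit of $R$, we may assume that
\begin{equation}\label{Eq:Omega}
|\omega_1-\omega_2|\asymp|\omega_3-\omega_4|\asymp T.
\end{equation}
Both conditions are preserved by adding an element of $R$ to $\omega$.

\begin{lemma}\label{Lemma:Count}
There is a set of $O((N+1)^{w-1})$ real numbers, independent of $\OO$, with the following property. If $\omega$ is as above and $\omega_1,\omega_3=O(1)$, then $\omega_1$ lies within $O(1/T)$ of this set.
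\end{lemma}

\begin{proof}
Put $\theta=\omega_1$. For $1\le s\le2^N$, put $b(s)=(s^{-1},\,s\Delta^{1/4},\,s,\,s^{-1}\Delta^{1/4})$. Suppose that $\gamma\in\OO$ satisfies $|\gamma|\ll b(s)$, and write $n\gamma=\xi+\zeta\omega$ with $\xi,\zeta\in R$. By \eqref{Eq:Omega} and $s^2\le T$,
\begin{equation}\label{Eq:Box}
|\zeta|\ll s,\qquad|\zeta'|\ll s^{-1},\qquad|\xi+\theta\zeta|\ll s^{-1},\qquad|\xi'|\ll s.
\end{equation}
If $s$ is given and $\theta$ is known up to $O(s^{-2})$, this leaves $O(1)$ possibilities for $\zeta$, and then $O(1)$ possibilities for $\xi$.

Write $nQ=G+H\omega$ with $F$-valued quadratic forms $G,H$ on the $\Q$-space $V$. We have $h_1(p(b(s)))=0$. So $b(s)^{-1}\OO$ lies in a fixed compact set, by Lemma~\ref{Lemma:Packing}(3) and \eqref{Eq:Height}. For $k=0,\dots,N$ we can therefore choose $x_k\in L$ with $Q(x_k)\ll b(2^k)$ and $Q(x_k)\notin F$. Then $0\ne H(x_k)\in R$, and \eqref{Eq:Box} gives $|H(x_k)|\ge|H(x_k)'|^{-1}\gg2^k$. Hence
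\begin{equation}\label{Eq:Approx}
\bigl|\theta+G(x_k)/H(x_k)\bigr|\ll4^{-k}.
\end{equation}
By \eqref{Eq:CS}, the estimates \eqref{Eq:Box} also apply to $\gamma=2B(x_j,x_k)$ with $s=2^{(j+k)/2}$.

Let $0=k_1<\dots<k_d$ be the indices $k$ for which $x_k$ is not in the $\Q$-span of its predecessors, and put $k_{d+1}=N+1$. As $d\le w$, there are at most $(N+1)^{w-1}$ possible sequences of indices. Fix one. Let $G_i,H_i$ be the matrices of $G,H$ on the span of $x_{k_1},\dots,x_{k_i}$, with respect to this basis. We show by induction on $i\le d+1$ that $\theta$ lies within $O(4^{-k_i})$ of one of $O(1)$ numbers independent of $\OO$. The case $i=d+1$ proves the lemma.

For $i=1$ this holds because $\theta=O(1)$. If it holds for some $i\le d$, then \eqref{Eq:Box} leaves $O(1)$ possibilities for $(G_i,H_i)$. Each of them determines the closed interval
\[
J=\{t\in\R:G_i+tH_i\text{ is positive semidefinite}\},
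\]
which contains $\theta$. For $k=k_{i+1}-1$, the vector $x_k$ lies in the span of $x_{k_1},\dots,x_{k_i}$. The function $G(x_k)+tH(x_k)$ changes sign at $t=-G(x_k)/H(x_k)$, so this point is not in the interior of $J$. By \eqref{Eq:Approx}, $\theta$ lies within $O(4^{-k_{i+1}})$ of an endpoint of $J$. This completes the induction.
\end{proof}

Apply the lemma after translating $\omega$ by elements of $R$ and relabeling the embeddings. We find that each of $(\omega_1,\omega_3)$, $(\omega_2,\omega_3)$ and $(\omega_1,\omega_4)$ lies, modulo $R$, within $O(1/T)$ of one of $O((N+1)^{2w-2})$ points. Fix these three points. Subtracting the first two gives
\[
(\omega_1-\omega_2,0)=y+(\xi,\xi')+O(1/T)
\]
with a known $y\in\R^2$ and some $\xi\in R$. Here $(\xi,\xi')$ lies in a known rectangle with sides $O(T)$ and $O(1/T)$, so there are $O(1)$ choices for $\xi$. Each choice determines $\omega_1-\omega_2$ up to $O(1/T)$, and hence its square up to $O(1)$. The same applies to $\omega_3-\omega_4$.

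These two squares are the conjugates of the discriminant $\delta\in\OO_F$ of $\omega$ over $F$. So there are $O(1)$ possibilities for $\delta$. We have $K=F(\sqrt\delta)$ and $\omega\in\frac12(\OO_F+\sqrt\delta)$. Thus $\delta$ leaves $O(1)$ possibilities for $\omega$ modulo $R$, and by \eqref{Eq:Index} also for $\OO$. Altogether there are $O((N+1)^{6w-6})$ orders for the given $N$. Summing over $N\ll\log X$ proves Theorem~\ref{Thm:General}(2).

\subsection{Orders attaining the bound}
The following construction is a relative version of Kim's octonary forms \cite{Ki}. A similar family of fields containing $\sqrt5$ appears in \cite{KM}.

Let $F$ have narrow class number one. Then it has a unit $\varphi>1$ of norm $-1$. For $j\ge2$, put
\[
\nu=\varphi^{2j},\qquad t=\nu+\nu^{-1}-1\in\Z,\qquad\ve=\tfrac12\bigl(t+\sqrt{t^2-4}\bigr),\qquad\eta=\varphi(\nu-\ve).
\]
We have $\nu>6$ and $\nu-2<\ve<\nu$, so $1<\nu/\ve<\frac32$. No real quadratic unit lies in this range, and hence $\ve\notin F$. Thus $\OO=\OO_F+\OO_F\ve$ is an order in a biquadratic field. Its discriminant $(\disc\OO_F)^2(t^2-4)^2$ tends to infinity with $j$.

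\begin{proposition}\label{Prop:Construction}
Let $(L_0,Q_0)$ be a universal $\OO_F$-lattice. The orthogonal sum of four copies of $L_0\otimes_{\OO_F}\OO$, with the forms $Q_0$, $\ve Q_0$, $\eta Q_0$ and $\ve\eta Q_0$, is a universal $\OO$-lattice.
\end{proposition}

\begin{proof}
The norm of $\nu-\ve$ to $F$ is $\nu^2-t\nu+1=\nu$, so $\eta$ is a unit of $\OO$. The images of $\ve$ and $\eta$ in $\R^4$ are
\[
(\ve,\ve^{-1},\ve,\ve^{-1})\quad\text{and}\quad\bigl(\varphi(\nu-\ve),\ \varphi(\nu-\ve^{-1}),\ \varphi^{-1}(\ve-\nu^{-1}),\ \varphi^{-1}(\ve^{-1}-\nu^{-1})\bigr),
\]
so both are totally positive. Since $\varphi\nu$ and $\varphi$ are units, any two of $1,\ve,\eta$ form an $\OO_F$-basis of $\OO$.

For $\alpha\succ0$, put $\psi(\alpha)=(\log(\alpha_1/\alpha_2),\log(\alpha_3/\alpha_4))$. The vectors $\psi(\ve)$ and $\psi(\eta)$ have signs $(+,+)$ and $(-,+)$, so they are independent. The plane is therefore covered by the triangles whose vertices are the images under $\psi$ of the triples
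\[
\{\mu,\mu\ve,\mu\eta\}\quad\text{and}\quad\{\mu\ve,\mu\eta,\mu\ve\eta\},\qquad\mu\in\ve^\Z\eta^\Z.
\]
Any two members of such a triple form an $\OO_F$-basis of $\OO$, and they lie in different classes of $\ve^\Z\eta^\Z$ modulo its squares.

Let $\alpha\in\OO^+$, and take a triangle containing $\psi(\alpha)$. The three first coordinates of its vertices define three closed intervals, one for each pair of vertices. The first coordinate of $\psi(\alpha)$ lies in at least two of them. The same holds for the second coordinate. So the triple contains a pair $\mu_1,\mu_2$ such that each coordinate of $\psi(\alpha)$ lies between those of $\psi(\mu_1)$ and $\psi(\mu_2)$.

Write $\alpha=\xi_1\mu_1+\xi_2\mu_2$ with $\xi_1,\xi_2\in\OO_F$. The condition on the first coordinate gives $\xi_1,\xi_2\ge0$, and the condition on the second gives $\xi_1',\xi_2'\ge0$. Hence $\xi_1,\xi_2\in Q_0(L_0)$. The elements $\xi_1\mu_1$ and $\xi_2\mu_2$ are thus represented by two different summands, and so $\alpha$ is represented.
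\end{proof}

Hence $m(\OO)\le4m(F)$, and Conclusion~\ref{Concl:II} gives equality for all large $j$. This completes the proof of Theorem~\ref{Thm:Sharp}(2).

For part (3), take $F=\Q(\sqrt5)$, $\varphi=\frac{1+\sqrt5}2$ and $j=6k$, and let $Q_0$ be the sum of three squares, which is universal by \cite{Ma}. Since $\varphi^{12}\equiv1\pmod{2\sqrt5}$, we have $t\equiv1\pmod{10}$. So $D_k=t^2-4$ is prime to $5$. If $D_k$ is square-free, then $\Z[\ve]$ is the ring of integers of $\Q(\sqrt{D_k})$ and has discriminant $D_k$. As this is coprime to the discriminant of $F$, the order $\OO$ is the ring of integers of $\Q(\sqrt5,\sqrt{D_k})$. Proposition~\ref{Prop:Construction} now gives a universal diagonal form in $12$ variables, and Theorem~\ref{Thm:Sharp} is proved.

\section*{Open questions}
It remains open whether infinitely many quartic \emph{fields} satisfy $m(K)=12$, or indeed $m(K)\le r$ for some $r$. By Theorem~\ref{Thm:General}(2), any such family is extremely sparse. One would also like an effective version of Theorem~\ref{Thm:Main}. It would be a step towards finding the least rank of a universal classical form over a biquadratic field, which is another question from \cite{KTZ}.

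\end{document}
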